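\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\ind{\mathbf 1}
\def\eps{\varepsilon}
\def\G{\mathbb G}
\def\E{\mathcal E}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Cubic partial sums of Walsh--Fourier series]{Almost everywhere convergence of cubic partial sums of multiple Walsh--Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic partial sums of a $d$-dimensional Walsh--Fourier series converge almost everywhere for every function in $L^p$, $p>1$. This is the Walsh analog of a theorem of Fefferman and Sj\"olin; for $d\ge2$ it was known in the range $p\ge2$. Convergence persists in $L\log^{(3d-1)/2}L\log\log\log L$, and for $d\geq 2$ it fails in $L\log^\sigma L$ whenever $\sigma<3d/2-1$. For $d=1$ we obtain divergence for all $\sigma<3/4$, so Bochkarev's exponent $1/2$ is not the threshold. The convergence proof is an induction on the number of parameters. It follows the method of proxy functions of Bakas and Parissis, which rests on the Chang--Wilson--Wolff inequality and its dual form.
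\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the pointwise convergence of Walsh--Fourier series in several variables. Let $\G=\{0,1\}^{\{0,1,2,\dots\}}$ be the Cantor group, with addition $\oplus$ and Haar probability measure, identified with $[0,1)$ by binary expansion. For an integer $n=\sum_tn_t2^t$ the Walsh--Paley function is $w_n(x)=(-1)^{\sum_t n_tx_t}$. The cubic partial sums of $f\in L^1(\G^d)$ and their maximal function are
\[
S_nf=\sum_{\xi\in\{0,\dots,n-1\}^d}\widehat f(\xi)\,w_{\xi_0}\otimes\dots\otimes w_{\xi_{d-1}},\qquad S^*f=\sup_n|S_nf|.
\]
For trigonometric series, cubic partial sums converge almost everywhere on $L^p$ for all $p>1$, by theorems of Fefferman \cite{Fe} and Sj\"olin \cite{Sj2} from 1971. For Walsh series their argument works only in $L^2$. To our knowledge the range $1<p<2$ has remained open, already for $d=2$. Our main result settles it in every dimension.

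\begin{theorem}\label{thm:main}
Let $d\ge1$. The operator $S^*$ is bounded on $L^p(\G^d)$ for $1<p<\infty$. Moreover, every bounded $f\ne0$ satisfies
\begin{equation}\label{eq:main}
\|S^*f\|_{1,\infty}\lesssim_d\|f\|_1\log^{\alpha_d}\Big(e^2\frac{\|f\|_\infty}{\|f\|_1}\Big),\qquad \alpha_d=\frac{3(d-1)}2+1 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
If $f\in L\log^{\alpha_d}L\log\log\log L(\G^d)$, in particular if $f\in L^p(\G^d)$ for some $p>1$, then $S_nf\to f$ almost everywhere.
\end{corollary}

Our second theorem shows that the price of $3/2$ powers of the logarithm for each additional variable cannot be lowered.

\begin{theorem}\label{thm:div}
Let $\beta_1=\frac34$ and $\beta_d=\frac{3(d-1)}2+\frac12$ for $d\ge2$. Let $\psi\colon[0,\infty)\to[1,\infty)$ be nondecreasing with $\psi(u)=o(\log^{\beta_d}u)$ as $u\to\infty$. Then there is a function $f$ on $\G^d$ with $\int|f|\psi(|f|)<\infty$ and $S^*f=\infty$ almost everywhere.
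\end{theorem}

For $d=1$ this improves Bochkarev's theorem \cite{Bo}, which has the exponent $1/2$. For $d\ge3$ we have $\beta_d>d$, whereas trigonometric cubic sums converge almost everywhere in $L\log^dL\log\log\log L$ \cite{An2}. The two systems therefore behave differently near $L^1$. We do not determine the exact threshold: a gap of $1/4$ in the exponent remains for $d=1$, and a gap of $1/2$ for $d\ge2$.

Let us describe the proof of Theorem~\ref{thm:main}. Fefferman's argument writes $S_nf$ as a sum of one-dimensional partial sums of functions $\Pi f$, where $\Pi$ projects onto the frequencies in which a given coordinate is the largest. For the Walsh system $\Pi$ is unbounded on $L^p$ for $p<2$; see Remark~\ref{rem:Pi}. We get around this with an idea from the work of Bakas and Parissis \cite{BP} on multiparameter Marcinkiewicz multipliers, which builds on \cite{TW,BCPV}. In their induction on the number of parameters, the object passed to a one-parameter estimate is a majorant, or \emph{proxy}, of the function. The proxies come from the dual form of the Chang--Wilson--Wolff inequality, and they save half a logarithm at each step.

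Our one-parameter estimate is Proposition~\ref{prp:one}. It uses $\Pi f$ only to count frequencies, and for that $L^2$ suffices. The size of the partial sums is controlled by a proxy, which turns out to be a maximal partial sum operator with one parameter fewer, applied to $f$ itself. This sets up the induction, which we run in $\ell^2$-valued form as in \cite{BP}. The exponent $\beta_d$, $d\ge2$, is the sharp exponent found there for $d$-parameter multipliers.

\subsection{Background and history}
After the theorems of Carleson \cite{Ca} and Hunt \cite{Hu}, almost everywhere convergence of one-dimensional Walsh series was proved by Billard \cite{Bi} in $L^2$ and by Sj\"olin \cite{Sj1} in $L^p$, $p>1$. Antonov \cite{An1} reached $L\log L\log\log\log L$ for trigonometric series, and Sj\"olin and Soria \cite{SS} did so for Walsh series. Thus Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are known for $d=1$. A recent preprint \cite{OA} proves convergence in $L\log L$ for trigonometric series. The strongest divergence results that we know of have $\psi(u)=o(\sqrt{\log u/\log\log u})$ for trigonometric series \cite{Ko2} and $\psi(u)=o(\sqrt{\log u})$ for Walsh series \cite{Bo}. These two give divergence everywhere, while Theorem~\ref{thm:div} concerns divergence almost everywhere.

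In several variables, the $L^2$ theory of square sums goes back to Tevzadze \cite{Te}; for the Walsh system we refer to \cite{SWS}. Konyagin \cite{Ko1} proved divergence of trigonometric cubic sums for $\psi(u)=o(\log^{d-1}u\log\log u)$. Fefferman's theorem also covers dilates of polygons, and Harris \cite{Ha} showed that in this generality it is false for Walsh series when $p<2$.

The tile selection in Section~\ref{sec:one} is the classical one of Carleson, Hunt and Sj\"olin, in the phase plane language of Thiele \cite{Th}. The combination of the Chang--Wilson--Wolff inequality with a union bound is due to Grafakos, Honz\'ik and Seeger \cite{GHS}. In Section~\ref{sec:div}, the pointwise choice of signs is in the spirit of \cite{CGHS}, and the use of short tags is borrowed from the fingerprinting method of complexity theory; compare \cite{AW}.

\subsection{Structure of the paper}
Section~\ref{sec:not} contains notation and two martingale lemmas. The one-parameter estimate is proved in Section~\ref{sec:one}, and the operators to which it is applied are introduced in Section~\ref{sec:model}. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:proof}, and Theorem~\ref{thm:div} in Section~\ref{sec:div}.

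\section{Notation and preliminaries}\label{sec:not}

Implicit constants, and constants denoted by $C$, depend only on $d$ unless indicated otherwise. We may and do take all functions to be real. For $n<2^K$ the sum $S_nf$ involves only the first $K$ digits of each variable. Until the end of Section~\ref{sec:proof} we therefore work on $G^d$, where $G=\{0,1\}^K$, with $0\le n<2^K$ and $0\le t<K$. No constant depends on $K$.

\subsection{Martingale differences}
On $G$, let $E_t$ be the average over the digits with index at least $t$, so that $E_K=I$. With $r_t=w_{2^t}$, set $D_t=E_{t+1}-E_t=r_tE_tr_t$. For $\xi\ge1$ let $\tp\xi=\lfloor\log_2\xi\rfloor$. Then $E_t$ retains the frequencies $\xi<2^t$, and $D_t$ those with $\tp\xi=t$. We also write $\oplus$ for digitwise addition of integers. One has $\xi<n$ if and only if $\xi\ne n$ and $n_{\tp(\xi\oplus n)}=1$. In one variable this gives
\begin{equation}\label{eq:paley}
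S_nf=w_n\sum_tn_tD_t(w_nf).
\end{equation}

The variables of $G^d$ are $x_0,\dots,x_{d-1}$. In Sections~\ref{sec:not}--\ref{sec:proof}, multiplication by $w_n$ on $G^d$ means multiplication by $w_n(x_0)$. A superscript $b$ indicates action in $x_b$, and a set as superscript indicates the product over its elements, as in $E_t^Y=\prod_{b\in Y}E_t^b$. A \emph{$Y$-cube of generation $t$} is a subset of $G^Y$ obtained by fixing the first $t$ digits of each variable in $Y$. We put $M^Yu=\max_{t\le K}E_t^Y|u|$, and note that $|E_{t+1}^Yu|\le2^dE_t^Y|u|$.

For $\emptyset\ne B\subset Y$ let
\[
L_t^{Y,B}=D_t^BE_t^{Y\setminus B}=\chi_tE_t^Y\chi_t,\qquad \chi_t=\prod_{b\in B}r_t(x_b).
\]
Thus $L_t^{Y,B}u$ is $\chi_t$ times an $E_t^Y$-measurable function, and $|L_t^{Y,B}u|\le E_t^Y|u|$. Moreover $E_{t+1}^Y-E_t^Y=\sum_BL_t^{Y,B}$, and the terms of this sum are orthogonal on each cube of generation $t$. If $0\in Y$ and $n\oplus n'<2^{i+1}$, then
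\begin{equation}\label{eq:sign}
n_tL_t^{Y,B}(w_nu)=w_{n\oplus n'}\,n_t'L_t^{Y,B}(w_{n'}u)\qquad\text{for all }t>i.
\end{equation}

\subsection{The Chang--Wilson--Wolff inequality and its dual}
Both lemmas below are standard.

\begin{lemma}\label{lem:tail}
Let $Q$ be a $Y$-cube of generation $t_0$, let $h$ be a function on $Q$, and let $\lambda>0$, $\kappa\ge1$. Put $d_t=\delta_tL_t^{Y,B}h$ with constants $\delta_t\in\{0,1\}$, and $\gamma_t=(E_t^Y|E_{t+1}^Yh|^2)^{1/2}$. Outside a subset of $Q$ of measure at most $4e^{-\kappa}|Q|$, the following hold for all $t_0\le i\le j\le K$.
\begin{enumerate}
\item[(i)] If $\sum_{t_0\le t<j}d_t^2\le\lambda^2$, then $|\sum_{i\le t<j}d_t|\le3\sqrt\kappa\,\lambda$.
\end{enumerate}
Outside a subset of the same size, the following holds for all such $i,j$.
\begin{enumerate}
\item[(ii)] If $\gamma_t\le\lambda$ for $t_0\le t<j$, then $|\sum_{i\le t<j}d_t|\le C\kappa\lambda$.
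\end{enumerate}
\end{lemma}

\begin{proof}
Since $E_t^Ye^{\theta d_t}=\cosh(\theta d_t)\le e^{\theta^2d_t^2/2}$, the sequence $\exp\sum_{t_0\le t<j}(\theta d_t-\theta^2d_t^2/2)$ is a supermartingale starting from $1$. Its maximum exceeds $e^\kappa$ on a set of measure at most $e^{-\kappa}|Q|$. Taking $\theta=\pm\sqrt\kappa/\lambda$ gives (i), with exceptional measure $2e^{-\kappa}|Q|$. This is the argument of \cite{CWW}.

For (ii), let $\sigma$ be the first $t\ge t_0$ with $\gamma_t>\lambda$, and $\sigma=K$ if there is none. The function $a_t=d_t^2\ind_{\{t<\sigma\}}$ is $E_t^Y$-measurable. On $\{\sigma>t_0\}$, the martingale $E_t^Yh$ stopped at $\sigma$ is bounded by $2^{d/2}\lambda$. By orthogonality, $E_i^Y\sum_{t\ge i}a_t\le2^d\lambda^2$ for all $i\geq t_0$. Summing over the largest index first, we get
\[
\int_Q\Big(\sum_ta_t\Big)^k\le k!\sum_{t_1\le\dots\le t_k}\int_Qa_{t_1}\cdots a_{t_k}\le k!\,(2^d\lambda^2)^k|Q|.
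\]
Hence $\sum_ta_t\le2^{d+1}\kappa\lambda^2$ outside a set of measure $2e^{-\kappa}|Q|$. Now apply (i) with $(2^{d+1}\kappa)^{1/2}\lambda$ in place of $\lambda$.
\end{proof}

Part (i) of the next lemma is the martingale form of the implicit square function estimate of \cite{TW,BCPV,BP}, and part (ii) is Stein's inequality \cite{St2}. The norm $\|\cdot\|_{L^p(\ell^2)}$ is always taken over all indices present.

\begin{lemma}\label{lem:proxy}
Let $1<p\le2$, and fix a variable $x_b$ and a set $Y$.
\begin{enumerate}
\item[(i)] For each finite family $\{f_\iota\}$ there are functions $f_{\iota,t}$ with $D_t^bf_{\iota,t}=D_t^bf_\iota$ and
$\|\{f_{\iota,t}\}\|_{L^p(\ell^2)}\lesssim\sqrt{p'}\,\|\{f_\iota\}\|_{L^p(\ell^2)}$.
\item[(ii)] $\|\{E_t^Yu_{\iota,t}\}\|_{L^p(\ell^2)}\le\sqrt{p'}\,\|\{u_{\iota,t}\}\|_{L^p(\ell^2)}$.
\end{enumerate}
For $2<p<\infty$ both statements hold with constants depending on $p$.
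\end{lemma}

\begin{proof}
Let $q=p'$. The Chang--Wilson--Wolff inequality \cite{CWW} states that $\|\sum_tD_t^bh\|_q\lesssim\sqrt q\,\|\{D_t^bh\}\|_{L^q(\ell^2)}$ for $q\geq2$. It extends to $\ell^2$-valued $h$: apply it to $\sum_\iota\zeta_\iota h_\iota$ with independent standard Gaussians $\zeta_\iota$, average the $q$th powers, and use Minkowski's inequality on the right. Therefore the functional
\[
\{D_t^bh_\iota\}_{\iota,t}\longmapsto\sum_{\iota,t}\int f_\iota D_t^bh_\iota
\]
has norm $O(\sqrt q\,\|\{f_\iota\}\|_{L^p(\ell^2)})$ on its domain in $L^q(\ell^2)$. Any norm-preserving extension is represented by a family $\{f_{\iota,t}\}$ as in (i).

The map in (ii) has norm $1$ on $L^p(\ell^p)$, and norm at most $p'$ on $L^p(\ell^\infty)$ by Doob's inequality. Interpolation gives the bound $(p')^{1-p/2}$. For $p>2$, (ii) follows by duality, and (i) holds with $f_{\iota,t}=D_t^bf_\iota$ by Burkholder's inequality.
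\end{proof}

\section{A one-parameter estimate with proxies}\label{sec:one}

Fix a set $Y$ containing $0$, with complement $V$ in $\{0,\dots,d-1\}$, and write $L_t=L_t^{Y,B}$ for some nonempty $B\subset Y$. In the following estimate, the function $g$ enters only through its $L^2$ norm, with an exponentially small factor.

\begin{proposition}\label{prp:one}
Suppose that $g$ and $H_n$, $0\le n<2^K$, are functions on $G^d$ with
\begin{equation}\label{eq:hyp}
L_tH_n=L_t\prod_{b\in V}(I-E_{t+1}^b)(w_ng)\qquad\text{for all }n,t.
\end{equation}
Set
\[
A=\max_n\Big|\sum_tn_tL_tH_n\Big|,\quad F=\max_n|H_n|,\quad \Sigma=\max_n\Big(\sum_t|L_tH_n|^2\Big)^{1/2}.
\]
For each $\kappa\ge1$ there is a function $\E$ with $\|\E\|_2\lesssim e^{-\kappa}\|g\|_2$ such that, pointwise,
\[
\textup{(a)}\ \ A\le C\kappa\,M^YF+\E,\qquad\qquad\textup{(b)}\ \ A\le C\sqrt\kappa\,\Sigma+\E.
\]
\end{proposition}

\subsection{Selection of tiles}
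Let $Z$ be a set of variables containing $0$, and freeze the other variables. A \emph{tile} of generation $t$ is a pair $P=(Q_P,\omega_P)$, where $Q_P$ is a $Z$-cube of generation $t$ and $\omega_P\subset[0,2^K)$ is a dyadic interval of $2^{t+1}$ integers. We say that $P'$ lies \emph{below} $P$ if $Q_{P'}\subset Q_P$ and $\omega_{P'}\supset\omega_P$. Let $P_t(x,n)$ be the tile of generation $t$ containing $(x,n)$. Then $P_{t+1}(x,n)$ lies below $P_t(x,n)$. For each tile fix some $n^P\in\omega_P$, and define the seminorm
\[
\gamma_P(u)=\Big(\frac1{|Q_P|}\int_{Q_P}|E_{t+1}^Z(w_{n^P}u)|^2\Big)^{1/2}.
\]
It does not depend on the choice of $n^P$. It is at most $\|u\|_\infty$, and at most $2^d$ times the average of $|u|$ over $Q_P$.

The quantity $|Q_P|\gamma_P(u)^2$ is the squared norm of the orthogonal projection $\ind_{Q_P}w_{n^P}E_{t+1}^Z(w_{n^P}u)$. This function is supported in $Q_P$, and its frequencies in $x_0$ lie in $\omega_P$. Two incomparable tiles have disjoint cubes or disjoint intervals. Hence, for pairwise incomparable tiles,
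\begin{equation}\label{eq:bessel}
\sum_P|Q_P|\,\gamma_P(u)^2\le\|u\|_{L^2(G^Z)}^2.
\end{equation}
If a family $\mathcal T$ of tiles is given for each value of the frozen variables, we write $\mathcal N(\mathcal T)$ for the integral of $\sum_{P\in\mathcal T}|Q_P|$ over these variables.

\begin{lemma}\label{lem:select}
Fix $Z$, $g$ and $\kappa\ge1$. For each $\lambda>0$ there are a set $X_\lambda\subset G^d$, families of tiles $\mathcal T_\lambda$, and indices $\tau(x,n)\in\{0,\dots,K\}$ with the following properties.
\begin{enumerate}
\item[(i)] If $x\notin X_\lambda$, then $|\sum_{t<j}n_tL_t^{Z,B'}(w_ng)(x)|\lesssim\lambda$ for all $n$, all $j\le\tau(x,n)$ and all nonempty $B'\subset Z$.
\item[(ii)] If $\tau=\tau(x,n)<K$, then $P_\tau(x,n)$ lies below a tile of $\mathcal T_\lambda$.
\item[(iii)] $\int_0^\infty\lambda\big(|X_\lambda|+e^{-\kappa}\mathcal N(\mathcal T_\lambda)\big)\,d\lambda\lesssim\kappa^3e^{-\kappa}\|g\|_2^2$.
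\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge0$ put $\eps_k=2^{-k}\lambda/\kappa$ and $R_k=e^{\kappa+2k}$. Let
\[
X'=\bigcup_{k\ge0}\big\{M^Z(g\ind_{\{|g|>R_k\eps_k\}})>2^{-d-2}\eps_k\big\}.
\]
The weak $(1,1)$ inequality for $M^Z$ and Fubini's theorem give
\begin{equation}\label{eq:X}
\int_0^\infty\lambda|X'|\,d\lambda\lesssim\sum_k4^k\kappa^2R_k^{-1}\|g\|_2^2\lesssim\kappa^2e^{-\kappa}\|g\|_2^2 .
\end{equation}

Call $P$ \emph{$k$-heavy} if $\gamma_P(g)>\eps_k$ and $Q_P$ is not contained in the corresponding slice of $X'$. Let $\mathcal T_k$ be the family of maximal $k$-heavy tiles. For a $k$-heavy tile, the parts of $g$ where $|g|\le\eps_k/4$ and where $|g|>R_k\eps_k$ each contribute at most $\eps_k/4$ to $\gamma_P(g)$. Applying \eqref{eq:bessel} to the remaining part, we obtain
\[
\mathcal N(\mathcal T_k)\le4\eps_k^{-2}\int_{\{\eps_k/4<|g|\le R_k\eps_k\}}|g|^2,
\]
and consequently
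\begin{equation}\label{eq:count}
\int_0^\infty\lambda\,\mathcal N(\mathcal T_k)\,d\lambda\le4^{k+1}\kappa^2\log(4R_k)\|g\|_2^2.
\end{equation}

Let $\tau_k(x,n)$ be the least $t$ such that $P_t(x,n)$ lies below a $k$-heavy tile, and $\tau_k=K$ if there is none. Then $\tau_{k+1}\le\tau_k$. We take $\tau=\tau_0$ and $\mathcal T_\lambda=\mathcal T_0$, so that (ii) holds.

For each $k\ge0$, each $P\in\mathcal T_{k+1}$ and each $B'$, apply Lemma~\ref{lem:tail}(ii) on $Q_P$ to $d_t=n_t^PL_t^{Z,B'}(w_{n^P}g)$, with parameters $\eps_k$ and $\kappa+2k$. Let $X_\lambda$ be the union of $X'$ and all the resulting exceptional sets. Then
\[
|X_\lambda|\lesssim|X'|+\sum_ke^{-\kappa-2k}\mathcal N(\mathcal T_{k+1}).
\]
Since $4<e^2$, property (iii) follows from \eqref{eq:X} and \eqref{eq:count}.

To prove (i), let $x\notin X_\lambda$ and $j\le\tau_0(x,n)$. If $t<\tau_k$, then $P_t(x,n)$ is not $k$-heavy, and since $x\notin X'$,
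\[
|L_t^{Z,B'}(w_ng)(x)|\le\gamma_{P_t(x,n)}(g)\le\eps_k.
\]
In particular, the terms with $t<\min_k\tau_k$ vanish. The other terms form the blocks $\tau_{k+1}\le t<j_k$, where $j_k=\min(\tau_k,j)$.

Consider a nonempty block, and choose $P\in\mathcal T_{k+1}$ above $P_{\tau_{k+1}}(x,n)$. The first term of the block is at most $\eps_k$. By \eqref{eq:sign}, the other terms agree, up to a common sign, with those for the frequency $n^P$. For $t<j_k$, the tile $P_t(x,n^P)$ lies above $P_{j_k-1}(x,n^P)=P_{j_k-1}(x,n)$, so it is not $k$-heavy. Thus the hypothesis of Lemma~\ref{lem:tail}(ii) holds at $x$, and the block contributes $O((\kappa+2k)\eps_k)$. Finally, $\sum_k(\kappa+2k)\eps_k\lesssim\lambda$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:one}}
Let $(\Gamma,\rho)$ be $(M^YF,\kappa)$ in case (a), and $(\Sigma,\sqrt\kappa)$ in case (b). Fix $\lambda>0$. For each $W\subset V$ apply Lemma~\ref{lem:select} with $Z=Y\cup W$, obtaining $X^W_\lambda$, $\mathcal T^W_\lambda$ and $\tau^W$. Put $\tau=\min_W\tau^W$.

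Expand $I-E_{t+1}^b=I-E_t^b-D_t^b$ in \eqref{eq:hyp}. This writes $L_tH_n$ as a signed sum of the $3^{|V|}$ terms $L_t^{Y\cup W,B\cup B'}(w_ng)$ with $B'\subset W\subset V$. Hence, for $x\notin\bigcup_WX^W_\lambda$ and all $n$,
\begin{equation}\label{eq:early}
\Big|\sum_{t<\tau(x,n)}n_tL_tH_n(x)\Big|\lesssim\lambda.
\end{equation}

For the remaining terms, let $P\in\mathcal T_\lambda^W$ and write $Q_P=Q^Y\times Q^W$. For each value of the variables in $W$ belonging to $Q^W$, apply Lemma~\ref{lem:tail} on $Q^Y$ to $d_t=n_t^PL_tH_{n^P}$. We use part (ii) with $2^d\lambda$ in place of $\lambda$ in case (a), and part (i) in case (b). The union $X''$ of all the exceptional sets satisfies $|X''|\lesssim e^{-\kappa}\sum_W\mathcal N(\mathcal T^W_\lambda)$.

Suppose that $x\notin X''$, $\Gamma(x)\le\lambda$ and $\tau=\tau(x,n)<K$. Choose $W$ with $\tau^W=\tau$, and a tile $P\in\mathcal T_\lambda^W$ above $P_\tau(x,n)$. The hypothesis of Lemma~\ref{lem:tail} holds at $x$ with $j=K$. Indeed, $\gamma_t\le2^dM^YF(x)$ in case (a), and $\sum_td_t^2\le\Sigma(x)^2$ in case (b). In both cases $|L_\tau H_n(x)|\le\Gamma(x)$. By \eqref{eq:hyp} and \eqref{eq:sign},
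\[
\Big|\sum_{t\ge\tau}n_tL_tH_n(x)\Big|\le\lambda+\Big|\sum_{t>\tau}n^P_tL_tH_{n^P}(x)\Big|\lesssim\rho\lambda.
\]
Together with \eqref{eq:early} and Lemma~\ref{lem:select}(iii), this yields a constant $C_0$ such that
\[
\int_0^\infty\lambda\,\big|\{A>C_0\rho\lambda,\ \Gamma\le\lambda\}\big|\,d\lambda\lesssim\kappa^3e^{-\kappa}\|g\|_2^2.
\]
Let $\E=A\ind_{\{A>2C_0\rho\Gamma\}}$. By Fubini's theorem the left side is at least $\frac38(C_0\rho)^{-2}\|\E\|_2^2$. Thus $A\le2C_0\rho\Gamma+\E$ and $\|\E\|_2^2\lesssim e^{-\kappa/2}\|g\|_2^2$. Replace $\kappa$ by $4\kappa$, and add the errors from the two cases. \qed

\section{A class of model operators}\label{sec:model}

We now introduce a family of operators that contains the pieces of $S_n$ and is closed under passing to proxies. Put $T_{n,t}^b=\sum_{s\ge t}n_sD_s^b$. For $Y\ni0$ with complement $V$, and $\emptyset\ne B\subset Y$, define
\[
A_n^{Y,B}f=\sum_tn_tL_t^{Y,B}\big(w_nT_{n,t+1}^Vf\big).
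\]
The variables in $Y$ share the scale $t$, and each variable in $V$ carries a scale of its own.

\begin{lemma}\label{lem:decomp}
The operator $S_n$ is a sum of $2^d-1$ operators. After a measure-preserving change of variables independent of $n$, each of them has the form $w_nA_n^{Y,\{0\}}$.
\end{lemma}

\begin{proof}
The symbol of $S_n$ is
\[
\sum_{t_0,\dots,t_{d-1}}\ \prod_bn_{t_b}\ind_{\{\tp(\xi_b\oplus n)=t_b\}}.
\]
Split the sum according to the set $Y$ of indices $b$ at which $t_b$ attains its minimum $t$. Relabel the variables so that $0\in Y$. Replace $x_0$ by $x_0\oplus\dots\oplus x_{d-1}$ and keep the other variables. The new frequencies are $\xi_0$ and $\eta_b=\xi_b\oplus\xi_0$ for $b\ne0$.

Suppose that $\tp(\xi_0\oplus n)=t$. Then $\tp(\xi_b\oplus n)=t$ if and only if $\eta_b<2^t$. For $s>t$, we have $\tp(\xi_b\oplus n)=s$ if and only if $\tp\eta_b=s$. Since $n_t^{|Y|}=n_t$, we obtain the symbol of $w_nA_n^{Y,\{0\}}$.
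\end{proof}

Let $\Pi^V$ be the Fourier multiplier whose symbol at $(\xi_0,\eta_1,\dots,\eta_{d-1})$ is the product, over $b\in V$, of the digits of $\xi_0$ in the positions $\tp\eta_b$. A factor with $\eta_b=0$ is taken to be $0$. Clearly $\|\Pi^Vf\|_2\le\|f\|_2$. Define
\begin{equation}\label{eq:H}
H_n^Yf=w_nf\quad\text{if }V=\emptyset,\qquad H_n^Yf=\sum_{\emptyset\ne B'\subset V}A_n^{Y\cup B',B'}f\quad\text{if }V\ne\emptyset.
\end{equation}
The next identity shows that Proposition~\ref{prp:one} applies to $A=\max_n|A_n^{Y,B}f|$, with $H_n=H_n^Yf$ and $g=\Pi^Vf$.

\begin{lemma}\label{lem:id}
With $L_t=L_t^{Y,B}$, we have for all $n$ and $t$
\[
L_t\big(w_nT_{n,t+1}^Vf\big)=L_tH_n^Yf=L_t\prod_{b\in V}(I-E_{t+1}^b)(w_n\Pi^Vf).
\]
\end{lemma}

\begin{proof}
We may assume that $V\ne\emptyset$. Expanding $T_{n,s}^b=n_sD_s^b+T_{n,s+1}^b$ gives
\[
T_{n,s}^V-T_{n,s+1}^V=n_s\sum_{\emptyset\ne B'\subset V}D_s^{B'}T_{n,s+1}^{V\setminus B'}.
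\]
Therefore $H_n^Yf=\sum_sE_s^Y\big(w_n(T_{n,s}^V-T_{n,s+1}^V)f\big)$. Now $L_tE_s^Y$ equals $0$ for $s\le t$ and $L_t$ for $s>t$. The sum telescopes, and $T^V_{n,K}=0$. This proves the first equality.

The operator $L_tw_n$ annihilates a character unless $\xi_0$ and $n$ agree in all digits above $t$. The product of the $I-E_{t+1}^b$ retains the characters with $\tp\eta_b>t$ for all $b\in V$. On characters with both properties, the symbol of $\Pi^V$ is $\prod_{b\in V}n_{\tp\eta_b}$, as is that of $T_{n,t+1}^V$. This identifies the first and third expressions.
\end{proof}

\begin{remark}\label{rem:Pi}
Let $d=2$ and $V=\{1\}$. Then $\Pi^V=\frac12\sum_sD_s^1(I-\sigma_s)$, where $\sigma_s$ flips the digit $s$ of $x_0$. For $f=\ind_{\{0\}}(x_0)\sum_{s<K}r_s(x_1)$ and $p<2$, we have $\|f\|_p\le K^{1/2}2^{-K/p}$ and $\|\Pi^Vf\|_p\ge\frac12K^{1/p}2^{-K/p}$. So $\Pi^Vf$ admits no $L^p$ bound uniform in $K$.
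\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section $\E$ denotes a nonnegative function with $\|\E\|_2\lesssim e^{-\kappa}\|f\|_2$, which may change from line to line. A factor in front of $\E$ that is polynomial in $\kappa$ is absorbed by using the relevant estimate with $2\kappa$ in place of $\kappa$. We first bound the proxies $F^Yf=\max_n|H_n^Yf|$.

\begin{proposition}\label{prp:ind}
For each $Y\ni0$, with complement $V$, there is an operator $\mathcal S^Y$ with nonnegative values that is subadditive, absolutely homogeneous and commutes with translations, such that
\begin{align}
F^Yf&\le C\kappa^{|V|/2}\mathcal S^Yf+\E, &&\kappa\ge1,\label{eq:pw}\\
\|\{\mathcal S^Yf_\iota\}\|_{L^p(\ell^2)}&\lesssim(p')^{|V|}\|\{f_\iota\}\|_{L^p(\ell^2)}, &&1<p\le2.\label{eq:vv}
\end{align}
For $2<p<\infty$, \eqref{eq:vv} holds with a constant depending on $p$.
\end{proposition}

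\begin{proof}
We use induction on $|V|$. If $V=\emptyset$, take $\mathcal S^Yf=|f|$. Otherwise, by \eqref{eq:H}, it suffices to treat $A=\max_n|A_n^{Y',B'}f|$, where $\emptyset\ne B'\subset V$ and $Y'=Y\cup B'$, and then to sum over $B'$. The complement of $Y'$ has at most $|V|-1$ elements.

Fix $b\in B'$ and write $L_t=L_t^{Y',B'}$. We have $L_t=L_tD_t^b$. Since $b\ne0$, the operator $D_t^b$ commutes with $H_n^{Y'}$. Hence, for every $n$,
\[
|L_tH_n^{Y'}f|=|L_tH_n^{Y'}D_t^bf|\le E_t^{Y'}F^{Y'}(D_t^bf).
\]
The right side does not involve $n$, so it controls $\Sigma$. By the inductive hypothesis,
\[
F^{Y'}(D_t^bf)\le C\kappa^{(|V|-1)/2}\mathcal S^{Y'}D_t^bf+\E_t,\qquad\|\E_t\|_2\lesssim e^{-\kappa}\|D_t^bf\|_2.
\]
The function $(\sum_t(E_t^{Y'}\E_t)^2)^{1/2}$ has $L^2$ norm $O(e^{-\kappa}\|f\|_2)$, because the $D_t^bf$ are orthogonal. Proposition~\ref{prp:one}(b) now gives
\[
A\le C\kappa^{|V|/2}\mathcal Sf+\E,\qquad \mathcal Sf=\Big(\sum_t\big(E_t^{Y'}\mathcal S^{Y'}D_t^bf\big)^2\Big)^{1/2}.
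\]
The operator $\mathcal S$ inherits the three structural properties from $\mathcal S^{Y'}$.

It remains to prove \eqref{eq:vv} for $\mathcal S$. Let $f_{\iota,t}$ be given by Lemma~\ref{lem:proxy}(i). The operator $D_t^b$ is a signed average of translations, and the corresponding unsigned average is $E_t^b$. Therefore
\[
\mathcal S^{Y'}D_t^bf_\iota=\mathcal S^{Y'}D_t^bf_{\iota,t}\le E_t^b\mathcal S^{Y'}f_{\iota,t}.
\]
Also $E_t^{Y'}E_t^b=E_t^{Y'}$. We apply in turn Lemma~\ref{lem:proxy}(ii), the inductive hypothesis with the index $(\iota,t)$, and Lemma~\ref{lem:proxy}(i):
\begin{align*}
\|\{\mathcal Sf_\iota\}\|_{L^p(\ell^2)}&\le\sqrt{p'}\,\|\{\mathcal S^{Y'}f_{\iota,t}\}\|_{L^p(\ell^2)}\\
&\lesssim(p')^{|V|-1/2}\|\{f_{\iota,t}\}\|_{L^p(\ell^2)}\lesssim(p')^{|V|}\|\{f_\iota\}\|_{L^p(\ell^2)}.
\end{align*}
The same chain applies for $p>2$, with constants depending on $p$.
\end{proof}

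\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:decomp} it suffices to estimate $A=\max_n|A_n^{Y,\{0\}}f|$. Here $|V|\le d-1$, so Proposition~\ref{prp:one}(a), \eqref{eq:pw} and the $L^2$ boundedness of $M^Y$ give
\begin{equation}\label{eq:final}
A\le C\kappa^{(d+1)/2}M^Y\mathcal S^Yf+\E.
\end{equation}
For $1<p\le2$ we have $\|M^Y\mathcal S^Yf\|_{1,\infty}\le\|\mathcal S^Yf\|_1\lesssim(p')^{d-1}\|f\|_p$. Letting $K\to\infty$, we obtain on $\G^d$
\[
\|S^*f\|_{1,\infty}\lesssim\kappa^{(d+1)/2}(p')^{d-1}\|f\|_p+e^{-\kappa}\|f\|_2.
\]
Choose $\kappa=p'=\log(e^2\|f\|_\infty/\|f\|_1)$. Then $\|f\|_p\le e\|f\|_1$ and $e^{-\kappa}\|f\|_2\le\|f\|_1$. Since $(d+1)/2+d-1=\alpha_d$, this proves \eqref{eq:main}.

Next, let $|f|\le\ind_U$ for a measurable set $U$. For $1<r<\infty$, \eqref{eq:final} and \eqref{eq:vv} give
\[
|\{S^*f>\lambda\}|\lesssim_r\big(\kappa^{r(d+1)/2}\lambda^{-r}+e^{-2\kappa}\lambda^{-2}\big)|U|.
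\]
Fix $1<p<\infty$. For $\lambda\le1$ take $\kappa=\log(e/\lambda)$ and $r=(1+p)/2$. For $\lambda>1$ take $\kappa=\lambda^{1/(d+1)}$ and $r=2p$. In both cases the right side is $O_p(\lambda^{-p}|U|)$. Thus $S^*$ is of restricted weak type $(p,p)$ for all $1<p<\infty$, and the strong bounds follow by Marcinkiewicz interpolation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Convergence on $L^2$ follows from the theorem and the density of Walsh polynomials. For general $f$ we use the summation argument of \cite{An1,Ar}. Let $f_k$ be the part of $f$ where $2^{2^{k-1}}<|f|\le2^{2^k}$. Distinguishing whether $\|f_k\|_1$ exceeds $2^{-2^k}$ or not, we get from \eqref{eq:main}
\[
\|S^*f_k\|_{1,\infty}\lesssim2^{k\alpha_d}\big(\|f_k\|_1+2^{-2^k}\big).
\]
By Kalton's inequality \cite{Ka}, $\|\sum_ku_k\|_{1,\infty}\lesssim\sum_{k\ge0}\log(k+2)\|u_k\|_{1,\infty}$. The hypothesis on $f$ says that $\sum_k2^{k\alpha_d}\log(k+2)\|f_k\|_1<\infty$. Hence $S^*(\sum_{k\ge j}f_k)\to0$ in measure as $j\to\infty$. Since $f-\sum_{k\ge j}f_k$ is bounded, the conclusion follows.
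\end{proof}

\section{Proof of Theorem~\ref{thm:div}}\label{sec:div}

The theorem follows from a finite construction.

\begin{proposition}\label{prp:ex}
For arbitrarily large $N$ there are a Walsh polynomial $f$ on $\G^d$ and a number $\lambda>0$ such that $\|f\|_1\le1$, $\|f\|_\infty\le2^{CN}$ and $\lambda\,|\{S^*f\ge\lambda\}|\gtrsim N^{\beta_d}$.
\end{proposition}

\subsection{Two ingredients}
Let $g\ge0$ be a function on $\{0,1\}^J$ with mean $1$, and let $c\colon\{0,1\}^J\to\{0,1\}^R$ be any map. Write the first $J+1+R$ digits of $x\in\G$, in order, as $(y,e,u)$, and set
\[
f_{g,c}(x)=2^{R+1}g(y)\ind_{\{e=0,\ u=c(y)\}}.
\]
This function has $L^1$ norm $1$. Let $n$ have the digits $(\nu,0,a)$, where $\nu\in\{0,1\}^J$ and $a\in\{0,1\}^R$. If $e=1$, the terms with $t>J$ in \eqref{eq:paley} vanish at $x$, and $n_J=0$. Hence
\begin{equation}\label{eq:code}
|S_nf_{g,c}(x)|=\Big|\sum_{t<J}\nu_tD_t\big(g\,w_\nu\,(-1)^{a\cdot c}\big)(y)\Big|\qquad\text{if }e=1.
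\end{equation}
We will choose $c$ so that $a$ can cancel the factor $w_\nu$. The coefficients $\nu_t$ are then free.

For odd $L$ and $v\in\{0,1\}^L$, let $\maj(v)$ be the sign of $\sum_tr_t(v)$, and put $\var(v)=\sum_t|D_t\maj(v)|$. The function $\maj$ has mean zero, and $\var$ is unchanged when all digits are flipped. By the Cauchy--Schwarz and Khintchine inequalities,
\begin{equation}\label{eq:var}
\int\var^2\le L,\qquad\int\var\ge\sum_t\int r_t\maj=\int\Big|\sum_tr_t\Big|\ge\sqrt{L/3}.
\end{equation}

\subsection{The case $d=1$}
Let $m=2^\ell\geq2$ and $L=m+1$. Write $y=(q^1,v^1,\dots,q^m,v^m)$, with tags $q^i\in\{0,1\}^\ell$ and blocks $v^i\in\{0,1\}^L$, so that $J=m(\ell+L)$. Define $b(y)\in\{0,1\}^{m^2}$ by
\[
b_{i,q}(y)=\ind_{\{q^i=q,\ \maj(v^i)=-1\}},\qquad1\le i\le m,\quad q\in\{0,1\}^\ell.
\]
Take $g=1$, $c(y)=(y,b(y))$ and $f=f_{g,c}$. Then $\|f\|_\infty\le2^{Cm^2}$.

Fix a point $x=(\bar y,1,u)$, with tags $\bar q^i$ and blocks $\bar v^i$. Let $a=(\nu,a')$, where $a'$ is the indicator of the set $\{(i,\bar q^i):1\le i\le m\}$. Then
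\[
w_\nu(y)(-1)^{a\cdot c(y)}=\prod_{i=1}^m\phi_i(q^i,v^i),\qquad\phi_i(q,v)=\begin{cases}\maj(v),&q=\bar q^i,\\1,&q\ne\bar q^i.\end{cases}
\]
The factors are independent, take the values $\pm1$, and have mean $1-1/m$. Suppose that $t$ is the position in $y$ of the digit $s$ of $v^i$. The tag $q^i$ precedes this digit, so
\[
\Big|D_t\Big(\prod_{i'}\phi_{i'}\Big)(\bar y)\Big|=(1-1/m)^{m-i}|D_s\maj(\bar v^i)|\ge e^{-1}|D_s\maj(\bar v^i)|.
\]
The product does not depend on $\nu$. In \eqref{eq:code} we may therefore choose $\nu$ to retain either the positive or the negative terms. This gives
\[
S^*f(x)\ge\frac1{2e}\sum_{i=1}^m\var(\bar v^i).
\]
By \eqref{eq:var} and the Paley--Zygmund inequality, the sum is at least $\frac m2\sqrt{L/3}$ with probability at least $1/12$. Thus $S^*f\gtrsim m^{3/2}$ on a set of measure at least $1/24$. This is Proposition~\ref{prp:ex} with $N=m^2$.

\subsection{The case $d\ge2$}
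Let $N$ be large and odd. Let $y$ consist of the blocks $v^{b,j}\in\{0,1\}^N$, where $0\le b<d$ and $0\le j<N$, in lexicographic order. Put
\[
c(y)=\Big(\bigoplus_jv^{b,j}\Big)_{0\le b<d},\qquad g_b(y)=\prod_j\big(1+\maj(v^{b,j})\big).
\]
Let $f_b=f_{g_b,c}$ and $f=f_0\otimes\dots\otimes f_{d-1}$. Here $R=dN$, so $\|f\|_1=1$ and $\|f\|_\infty\le2^{CN}$.

Given $\mu^0,\dots,\mu^{d-1}\in\{0,1\}^N$, let $\nu$ equal $\mu^b$ on every block $v^{b,j}$, and let $a=(\mu^0,\dots,\mu^{d-1})$. Then $w_\nu(-1)^{a\cdot c}=1$. By \eqref{eq:code}, on $\{e=1\}$ we have $|S_nf_b|=|\sum_t\nu_tD_tg_b|$, and this depends on $n$ only through $\mu^b$. Let $U_b$ be its maximum over $\mu^b$ on $\{e=1\}$, and put $U_b=0$ on $\{e=0\}$. The $\mu^b$ can be chosen independently, so
\[
S^*f\ge U_0\otimes\dots\otimes U_{d-1}.
\]

Write $\Theta_\mu=\sum_s\mu_sD_s\maj$. For $0\le j<N$, consider the event that $e=1$, that $\maj(v^{b,i})=1$ for $i<j$, and that $\maj(v^{b,j})=-1$. These events are disjoint and have measure $2^{-j-2}$. On the $j$th event,
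\[
\sum_t\nu_tD_tg_b=\sum_{i\le j}2^i\Theta_{\mu^b}(v^{b,i}).
\]
Choose $\mu^b$, as a function of $v^{b,j}$ alone, so that $|\Theta_{\mu^b}(v^{b,j})|\ge\frac12\var(v^{b,j})$. By \eqref{eq:var}, the Paley--Zygmund inequality and the symmetry of $\var$, this is at least $\frac14\sqrt{N/3}$ with conditional probability at least $1/12$.

The blocks with $i<j$ are conditionally independent of $v^{b,j}$, and $\|\Theta_\mu\|_2\le1$ for each $\mu$. Given $v^{b,j}$, the sum $\sum_{i<j}2^i|\Theta_{\mu^b}(v^{b,i})|$ therefore has conditional mean at most $\sqrt2\cdot2^j$. It is at most $3\cdot2^j$ with conditional probability at least $1/2$. For large $N$ we thus obtain disjoint sets $\Omega_{b,j}$ with
\[
|\Omega_{b,j}|\gtrsim2^{-j},\qquad U_b\gtrsim2^j\sqrt N\quad\text{on }\Omega_{b,j}.
\]
There are $\gtrsim N^{d-1}$ tuples with $j_0+\dots+j_{d-1}=N-1$. The corresponding sets $\prod_b\Omega_{b,j_b}$ are disjoint, each has measure $\gtrsim2^{-N}$, and $S^*f\gtrsim2^NN^{d/2}$ on each of them. Since $d-1+d/2=\beta_d$, Proposition~\ref{prp:ex} is proved.

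\subsection{Conclusion of the proof}
We use Stein's method of random translations \cite{St1}. Take examples $f_k,\lambda_k$, $k\ge1$, from Proposition~\ref{prp:ex}. Choose their parameters $N_k$ so large that the numbers $c_k=4^{-k}/\psi(2^{CN_k})$ satisfy $c_kN_k^{\beta_d}\to\infty$. Let $\delta_k=|\{S^*f_k\ge\lambda_k\}|$ and $m_k=\lceil1/\delta_k\rceil$. With independent random signs $\eps_{k,i}$ and independent uniform points $z_{k,i}\in\G^d$, set
\[
u_k=\frac1{m_k}\sum_{i=1}^{m_k}\eps_{k,i}f_k(\cdot\oplus z_{k,i}),\qquad f=\sum_{k\ge1}c_ku_k.
\]
Then $\|u_k\|_1\le1$ and $\|u_k\|_\infty\le2^{CN_k}$. At almost every point, $|f|\le2^kc_k|u_k|$ for some $k$. Since $2^kc_k\le1$, every realization satisfies
\[
\int|f|\psi(|f|)\le\sum_k2^kc_k\psi(2^{CN_k})\le1.
\]

Fix $x$ and $k$. With probability at least $1-1/e$ there are $i$ and $n$ with $|S_nf_k(x\oplus z_{k,i})|\ge\lambda_k$. In that case, whatever the other signs are, one of the two values of $\eps_{k,i}$ gives
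\[
|S_nf(x)|\ge c_k\lambda_k/m_k\gtrsim c_kN_k^{\beta_d}.
\]
Letting $k\to\infty$, we see that $S^*f(x)=\infty$ with probability at least $\frac12(1-1/e)$. Each $u_k$ is a Walsh polynomial, so this is a tail event, and its probability is $1$. By Fubini's theorem, almost every realization has $S^*f=\infty$ almost everywhere. \qed

\end{document}
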